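\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Wu}{W^{\mathrm u}}
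\newcommand{\Ws}{W^{\mathrm s}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Kupka--Smale property and chaos in analytic convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kupka--Smale theorem for billiards in analytic strongly convex bodies of any dimension. For a residual and prevalent set of tables, every periodic orbit is nondegenerate, and every homoclinic or heteroclinic intersection between hyperbolic periodic orbits is transverse. In the plane, moreover, generically all hyperbolic periodic orbits have homoclinic points and all other periodic orbits are stable. We deduce that tables with a horseshoe are open and dense in every dimension. We also show that almost every linear image of any analytic planar table other than an ellipse has positive topological entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

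In a \emph{convex billiard}, a particle travels along the chords of a convex body $\Omega\subset\R^d$ and is reflected elastically at the boundary. The table is \emph{strongly convex} if its boundary has positive definite second fundamental form. The passage from one chord to the next is then a symplectic map, whose study goes back to Birkhoff~\cite{Bir}. In the plane, ellipses are integrable, and all sufficiently smooth tables have invariant curves near the boundary~\cite{Laz}. A typical table is expected to combine this regular motion with chaos.

The first description of a typical diffeomorphism is the Kupka--Smale theorem: periodic orbits are nondegenerate, and their stable and unstable manifolds meet transversally. Its usual proof does not apply to billiards. A deformation of the boundary near a point acts on all orbits reflected there, and one orbit can be reflected at that point several times, with effects that may cancel.

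For smooth tables, the periodic part of the theorem is due to Petkov and Stojanov~\cite{PS,Sto}. In the plane, Donnay~\cite{Don} made a heteroclinic orbit transverse by changing the curvature at a reflection point. Dias Carneiro, Oliffson Kamphorst and Pinto-de-Carvalho~\cite{DOP07} proved that, generically, two invariant manifolds which meet have \emph{at least one} transverse intersection. Xia and Zhang~\cite{XZ} deduced that every hyperbolic periodic point of a generic smooth planar table has a transverse homoclinic point. They point out in \cite[Section~2.3]{XZ} that these results fall short of the Kupka--Smale property, since other intersections may remain tangent. See \cite{Che} for a variational approach to homoclinic orbits, and \cite{BBG} for symplectic billiards. In arbitrary dimension, Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres~\cite{BDLGT} showed that tables with a horseshoe are dense in the $\cC^2$ topology.

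The analytic case was recently taken up by Baldom\'a, Florio, Leguil and M.-Seara~\cite{BFLS}. They prove that a generic analytic planar table has one \emph{maximizing} periodic orbit of each rational rotation number, that this orbit is hyperbolic, and that its \emph{homoclinic} intersections are all transverse. Their argument uses Aubry--Mather theory to control repeated reflections at a point, and so is tied to maximizing orbits and to the plane.

We remove these restrictions. Our main result reads, informally, as follows.

\begin{theoalph}\label{thmA}
In every dimension, a generic analytic strongly convex billiard is Kupka--Smale and has a horseshoe. In the plane, each of its periodic orbits is either hyperbolic with homoclinic points on all its branches, or elliptic and stable.
\end{theoalph}

Here ``generic'' holds both in the sense of Baire and in the sense of probability one. The Kupka--Smale statement also holds in the class $\cC^j$, $2\le j\le\infty$, where to our knowledge it is new even in the plane.

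The proof does not try to exclude repeated reflections. They can indeed make the first-order (Melnikov) term vanish for \emph{every} deformation. This happens for an orbit with $x_{-n}=x_n$, when the tangency is carried by a Jacobi field with $\xi_{-n}=-\xi_n$. We use a second-order term instead. If the curvature is changed at a point, all visits of the orbit to that point contribute with the same sign, so no cancellation is possible. In a suitable one-parameter family, the degenerate orbits at which the first-order term vanishes are then isolated, and Sard's theorem takes care of the others.

The curvature perturbation is the one used in \cite{Don,DOP07}. Passing from localized to analytic deformations through an open condition is an idea of Zehnder~\cite{Zeh}, brought to billiards in \cite{BFLS}; see also \cite{BT}. Heteroclinic orbits are treated as zeros of a Fredholm map, following Palmer~\cite{Pal}.

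Our second result shows that, in the plane, linear deformations already produce chaos.

\begin{theoalph}\label{thmB}
Let $\Omega$ be any analytic strongly convex planar table other than an ellipse. For all $A\in GL_2(\R)$ outside a closed set of measure zero, the billiard in $A\Omega$ has positive topological entropy.
\end{theoalph}

Answering a question of Berger, \cite[Corollary~2.7]{BFLS} gives positive entropy on an open and dense set of trigonometric polynomial tables, by perturbations whose degree is not controlled. Theorem~\ref{thmB} gives it for almost every table of each \emph{fixed} degree $n\ge2$. The proof continues a separatrix connection analytically while the table is flattened onto its diameter. The continuation step is analogous to the results of \cite{AMS,FS} on invariant curves filled with periodic points. A limiting regime in which a focal property singles out ellipses also appears, for Kepler billiards, in \cite{BBDT}.

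We do not prove that \emph{every} non-elliptic table has positive entropy; see \cite{Gut} for the relation of this problem to the Birkhoff conjecture. The rigidity theorems announced in \cite{OAI} assume a foliation by invariant curves, which zero entropy is not known to provide.

Section~\ref{sec:main} contains the precise statements. The Kupka--Smale theorem is proved in Section~\ref{sec:KS}, except for one computation postponed to Section~\ref{sec:second}. Sections~\ref{sec:planar} and~\ref{sec:diam} complete the proof of Theorem~\ref{thmA}, and Section~\ref{sec:affine} proves Theorem~\ref{thmB}.

\section{Main results}\label{sec:main}

\subsection{Topology}
Fix $d\ge2$, let $M\subset\R^d$ be the unit sphere, and put
\[
k:=2d+2 .
\]
For $d=2$ we identify $M$ with $\T=\R/\Z$. Write $\cC^j=\cC^j(M,\R^d)$, with norm $\|\cdot\|_j$ if $j<\infty$. For $2\le j\le\infty$, let $\cB^j\subset\cC^j$ be the open set of embeddings $\gamma$ whose image bounds a strongly convex body. We call its elements \emph{tables}.

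For $r>0$, let $\cC^\omega_r$ be the Banach space of maps $M\to\R^d$ with a bounded holomorphic extension to
\[
\Big\{z\in\mathbb C^d:\ \textstyle\sum z_i^2=1,\ |\Im z|<\sinh 2\pi r\Big\},
\]
with the supremum norm, and let $\cB_r=\cC^\omega_r\cap\cB^2$. For $d=2$ this domain is the strip $|\Im s|<r$, and $\cB_r$ is the space considered in \cite{BFLS}. The space $\cC^\omega_r$ is continuously included in $\cC^k$. It is dense there, because it contains the polynomial maps.

One notion of smallness will serve for all these spaces.

\begin{definition}
A closed set $F\subset\cC^k$ is \emph{thin} if there is a nonempty open set $O\subset\cC^k$ such that, for all $w\in O$ and $\gamma\in\cC^k$, the set $\{t\in\R:\gamma+tw\in F\}$ has Lebesgue measure zero. A set is \emph{negligible} if it is covered by countably many thin sets.
\end{definition}

\begin{lemma}\label{lem:negl}
Let $\cN$ be negligible. Let $V$ be a Banach or Fr\'echet space continuously and densely included in $\cC^k$, such as $\cC^\omega_r$ or $\cC^\infty$.
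\begin{enumerate}[label=(\roman*)]
\item $\cN\cap V$ is meagre in $V$.
\item Let $e_1,e_2,\ldots\in V$ span a dense subspace of $\cC^k$. Let $a_1,a_2,\ldots$ be independent real random variables with densities, such that $\sum a_ie_i$ converges almost surely in $V$. Then, for every $\gamma\in V$, almost surely $\gamma+\sum a_ie_i\notin\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat a thin set $F$. The set $F\cap V$ is closed in $V$. It has empty interior because $O\cap V\neq\emptyset$. For (ii), note that $O$ contains a linear combination $w$ of $e_1,\dots,e_n$ for some $n$. Condition on $(a_i)_{i>n}$, and apply Fubini's theorem in $\R^n$ along the direction corresponding to $w$.
\end{proof}

In particular, the complement of $\cN$ in $V$ is prevalent in the sense of \cite{HSY}. In the plane, (ii) applies to random Fourier series with rapidly decreasing coefficients.

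\subsection{Statement of main results}
We describe a chord by its endpoints, so that the phase space is
\[
\A=\{(x,x')\in M\times M:\ x\ne x'\}.
\]
The billiard map $f=f_\gamma$ sends a chord $(x_{n-1},x_n)$ to the next one $(x_n,x_{n+1})$. For $\gamma\in\cB^j$ it is a symplectic $\cC^{j-1}$ diffeomorphism of $\A$. It extends continuously, as the identity, to the grazing directions. For $d=2$ the resulting compact phase space is the usual closed annulus.

\begin{definition}
A table $\gamma\in\cB^2$ is \emph{Kupka--Smale} if the following hold.
\begin{enumerate}[label=(KS\arabic*)]
\item\label{KS1} For every $N$ and every fixed point $z\in\A$ of $f^N$, the number $1$ is not an eigenvalue of $Df^N(z)$.
\item\label{KS2} For all hyperbolic periodic orbits $\cP,\cP'$, equal or not, $\Wu(\cP)$ and $\Ws(\cP')$ are transverse at each of their common points.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:KS}
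For every $d\ge2$, the tables in $\cB^k$ which are not Kupka--Smale form a negligible set. The Kupka--Smale tables are residual in $\cB_r$ for every $r>0$, and in $\cB^j$ for every $2\le j\le\infty$.
\end{theorem}

An elliptic periodic point of a surface map is \emph{Moser stable} if it has arbitrarily small closed disk neighbourhoods which are invariant under the return map, with minimal dynamics on their boundary circles.

\begin{theorem}\label{thm:planar}
Let $d=2$. Every $\gamma\in\cB^\infty$ outside a negligible set is Kupka--Smale and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{pa} Each branch of each hyperbolic periodic point contains homoclinic points, all of them transverse.
\item\label{pb} Every other periodic point is elliptic, with irrational rotation angle and nonzero first Birkhoff coefficient, and is Moser stable.
\item\label{pc} For every rational $p/q\in(0,1)$ there is exactly one maximizing periodic orbit of rotation number $p/q$, and it is hyperbolic.
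\end{enumerate}
In particular, these properties are residual and prevalent in $\cB_r$.
\end{theorem}

The main theorem of \cite{BFLS} is item \ref{pc} together with the case of \ref{pa} where the orbit is maximizing. We use no result of that paper.

\begin{theorem}\label{thm:horseshoe}
Let $d\ge2$. Let $\mathcal H$ be the $\cC^2$-open set of tables having a hyperbolic periodic orbit with a transverse homoclinic point. Then $\cB^k\setminus\mathcal H$ is negligible. Hence an open, dense and prevalent set of tables in $\cB_r$, and in $\cB^\infty$, have a horseshoe and positive topological entropy.
\end{theorem}

A \emph{diameter} of a table is a chord of maximal length.

\begin{theorem}\label{thm:affine}
Let $\Omega\subset\R^2$ be an analytic strongly convex table which is not an ellipse.
\begin{enumerate}[label=(\roman*)]
\item Choose any diameter of $\Omega$ as the horizontal axis, and let
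\[
\Omega_\eps=\{(X,\eps Y):(X,Y)\in\Omega\}.
\]
For each $\eps_0<1$, the billiard in $\Omega_\eps$ has positive topological entropy for all but finitely many $\eps\in(0,\eps_0]$.
\item The billiard in $A\Omega$ has positive topological entropy for all $A\in GL_2(\R)$ outside a closed set of measure zero.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:degree}
Let $n\ge2$, and let $\mathcal T_n\subset\R^{4n+2}$ be the open set of planar tables parametrized by trigonometric polynomials of degree at most $n$. The topological entropy is positive on an open subset of $\mathcal T_n$ of full Lebesgue measure.
\end{corollary}

The range $n\ge 2$ is optimal, since $\mathcal T_1$ consists of ellipses.

\section{Proof of Theorem~\ref{thm:KS}}\label{sec:KS}

\subsection{Preliminaries}
Let $\tau(x,x')=|\gamma(x)-\gamma(x')|$. A sequence $x=(x_n)_{n\in\Z}$ in $M$ with $x_n\ne x_{n+1}$ is an orbit of $\gamma$ if and only if
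\[
\partial_2\tau(x_{n-1},x_n)+\partial_1\tau(x_n,x_{n+1})=0\qquad\text{for all }n .
\]
Let $u_n$ be the unit vector pointing from $\gamma(x_n)$ to $\gamma(x_{n+1})$, let $\nu(x)$ be the outward unit normal at $\gamma(x)$, and let $\varphi_n$ be the angle of incidence. The orbit equation reads
\begin{equation}\label{eq:reflection}
u_{n-1}-u_n=c_n\,\nu(x_n),\qquad c_n=2\cos\varphi_n\in(0,2].
\end{equation}

An orbit has \emph{type $N$} if it is $N$-periodic, where $N$ need not be the least period. It has \emph{type $\infty$} if it converges to a hyperbolic periodic orbit in the past and to one in the future. In both cases it has compact closure in $\A$.

Fix $\gamma_0\in\cB^k$ and an orbit $x$ of $\gamma_0$ of one of these types. Let $\psi(y)=(y,\sqrt{1-|y|^2})$ for $y\in\R^{d-1}$, $|y|<\frac12$. Choose $R_n\in O(d)$ such that the chart $\psi_n=R_n\psi$ is centred at $x_n$, with $R_{n+N}=R_n$ for type $N$.

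Let $E$ be the space of sequences in $\R^{d-1}$ which are $N$-periodic (type $N$) or bounded (type $\infty$), with the supremum norm. We write $\langle\xi,\eta\rangle=\sum_n\xi_n\cdot\eta_n$. The sum is over one period for type $N$. For type $\infty$ it is over $\Z$, and is used only when one factor is summable.

For $(y,\gamma)$ near $(0,\gamma_0)$ in $E\times\cC^k$, set $q_n=\gamma\psi_n(y_n)$ and
\begin{equation}\label{eq:E}
\cE(y,\gamma)_n=\big[D(\gamma\psi_n)(y_n)\big]^{\top}
\left(\frac{q_n-q_{n-1}}{|q_n-q_{n-1}|}-\frac{q_{n+1}-q_n}{|q_{n+1}-q_n|}\right).
\end{equation}
Then $\cE(y,\gamma)=0$ exactly when $(\psi_n(y_n))_n$ is an orbit of $\gamma$.

The map $\cE$, with values in $E$, is of class $\cC^{k-1}$. Indeed, the sequences $(q_n)$ and $(D(\gamma\psi_n)(y_n))$ are linear in $\gamma$. They are $\cC^{k-1}$ functions of $(y,\gamma)$, because the derivatives of order at most $k$ of the maps $\gamma\psi_n$ are bounded and equicontinuous, uniformly in $n$. Finally, \eqref{eq:E} is a fixed smooth function of these sequences, and the chord lengths are bounded below.

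The operator $H=\cE_y(0,\gamma_0)$ is symmetric and block tridiagonal. Its off-diagonal blocks represent the bilinear forms
\[
\partial_{12}\tau(\xi,\xi')=-\tau^{-1}\,(\pi_nD\gamma_0\,\xi)\cdot(\pi_nD\gamma_0\,\xi'),
\]
where $\pi_n$ is the orthogonal projection onto $u_n^\perp$. Since chords are transverse to the boundary, these blocks have uniformly bounded inverses. The solutions of $H\xi=0$, called \emph{Jacobi fields}, are the sequences with $(\xi_n,\xi_{n+1})=Df^n(\xi_0,\xi_1)$. In particular,
\begin{equation}\label{eq:jacobi}
H\xi=0\ \text{ and }\ \xi_0=\xi_1=0\quad\Longrightarrow\quad\xi=0 .
\end{equation}

Let $K\subset E$ be the kernel of $H$. We call $\kappa=\dim K\le 2d-2$ the \emph{nullity} of the orbit. It does not depend on the charts. For type $N$ we have $K\simeq\ker(Df^N-I)$. For type $\infty$ we have $K\simeq T\Wu\cap T\Ws$, where the tangent spaces are taken at $(x_0,x_1)$, and the elements of $K$ decay exponentially in both directions. Since $f$ is symplectic, $T\Wu$ and $T\Ws$ both have dimension $d-1$. Therefore \emph{a table is Kupka--Smale if and only if all its orbits of all types have nullity zero}.

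\subsection{Reduction to finite dimension}
Let $K^\perp\subset E$ be the orthogonal of $K$ for $\langle\cdot,\cdot\rangle$. Then $E=K\oplus K^\perp$, and the corresponding projection $\Pi\colon E\to K$ is bounded. The next lemma is standard; compare \cite{Pal}.

\begin{lemma}\label{lem:fredholm}
The range of $H$ is $K^\perp$. Hence $\Pi H=0$, and $H$ is an isomorphism of $K^\perp$.
\end{lemma}

\begin{proof}
By symmetry, the range is contained in $K^\perp$, which has codimension $\kappa$. This settles type $N$.

For type $\infty$, the equation $H\xi=\eta$ is a first-order system for $\zeta_n=(\xi_n,\xi_{n+1})$ with bounded forcing. Its homogeneous part is the derivative cocycle along the orbit, which has an exponential dichotomy on each half-line. So there are bounded solutions $\zeta^+$ on $n\ge0$ and $\zeta^-$ on $n\le0$, depending linearly on $\eta$. They can be corrected into one bounded solution on $\Z$ as soon as $\zeta_0^+-\zeta_0^-\in T\Ws+T\Wu$. This subspace has codimension $\kappa$ in $\R^{2d-2}$. Hence the range of $H$ has codimension at most $\kappa$.
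\end{proof}

We now make a Lyapunov--Schmidt reduction. For small $v\in K$ and $\gamma$ near $\gamma_0$, the equation $(I-\Pi)\cE(v+z,\gamma)=0$ has a unique small solution $z=z(v,\gamma)\in K^\perp$. Put
\[
\Psi(v,\gamma)=\Pi\,\cE\big(v+z(v,\gamma),\gamma\big)\in K .
\]
The maps $z$ and $\Psi$ are $\cC^{k-1}$. The small zeros of $\cE(\cdot,\gamma)$ correspond to the small zeros of $\Psi(\cdot,\gamma)$. At corresponding zeros, $\cE_y$ and $\Psi_v$ have kernels of the same dimension. Consequently, an orbit of $\gamma$ which is uniformly close to $x$, and has the same type and nullity, gives a solution of
\begin{equation}\label{eq:degenerate}
\Psi(v,\gamma)=0,\qquad \Psi_v(v,\gamma)=0 .
\end{equation}

\subsection{One-parameter families}
Let $G$ be a $\cC^2$ map from an open subset of $K\times\R$ to $K$. We say that $G$ is \emph{good} at a point if its derivative
\[
(v,t)\longmapsto dG(v,t)\in L(K\times\R,K)
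\]
is an immersion at that point. This is an open condition on the second derivative of $G$.

\begin{lemma}\label{lem:sard}
Let $\kappa\ge1$, and let $G$ be of class $\cC^{\max(2,\kappa)}$ and good at every point. Then the set of $t$ for which there is $v$ with $G(v,t)=0$ and $G_v(v,t)=0$ has measure zero.
\end{lemma}

\begin{proof}
Consider first the solutions with $G_t=0$. They are zeros of the immersion $dG$, so they are isolated and form a countable set.

Near a solution with $G_t\ne0$, some component $G^i$ has $G^i_t\neq0$. Its zero set is locally a graph $t=e(v)$, with $e$ of class $\cC^\kappa$. At each solution in this neighbourhood we have $de=0$, so $t$ is a critical value of $e$. By Sard's theorem these values have measure zero. Countably many such neighbourhoods suffice.
\end{proof}

The main point is that good families always exist, whatever the coincidences among the points $x_n$. This is proved in Section~\ref{sec:second}.

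\begin{proposition}\label{prop:good}
If $\kappa\ge1$, there is $w\in\cC^\infty$ such that $G(v,t)=\Psi(v,\gamma_0+tw)$ is good at $(0,0)$.
\end{proposition}

\begin{corollary}\label{cor:local}
If $\kappa\ge1$, then for small $\rho>0$ the following set is thin:
\[
F=\big\{\gamma:\ \|\gamma-\gamma_0\|_k\le\rho,\ \text{and \eqref{eq:degenerate} has a solution with }\|v\|\le\rho\big\}.
\]
\end{corollary}

\begin{proof}
The set $F$ is closed, because closed balls of $K$ are compact. The second derivative of $\Psi$ is continuous on a neighbourhood of $(0,\gamma_0)$ in $K\times\cC^k$. So there are $\rho>0$ and an open set $O\ni w$ with the following property. For all $w'\in O$ and $\gamma\in\cC^k$, the map $(v,t)\mapsto\Psi(v,\gamma+tw')$ is good at every point with $\|v\|<2\rho$ and $\|\gamma+tw'-\gamma_0\|_k<2\rho$. Since $k-1\ge\max(2,\kappa)$, Lemma~\ref{lem:sard} applies.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:KS}}
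Fix a type and an integer $\kappa\ge1$. Let $S$ be the set of pairs $(\gamma,x)$, where $\gamma\in\cB^k$ and $x$ is an orbit of $\gamma$ of that type with nullity $\kappa$. Give $S$ the $\cC^k$ distance in $\gamma$ and the uniform distance in $x$.

The space $\cC^k$ is separable. So is the space of sequences in $M$ which are asymptotic to periodic sequences at both ends. Hence $S$ is separable, and therefore Lindel\"of. By Corollary~\ref{cor:local}, each point of $S$ has a neighbourhood in $S$ whose projection to $\cC^k$ lies in a thin set. So the projection of $S$ is negligible. Taking the union over all types and all $\kappa$ proves the first assertion. Lemma~\ref{lem:negl} then gives residuality in $\cB_r$ and in $\cB^j$ for $k\le j\le\infty$.

It remains to treat $2\le j<k$. For $m\ge1$, let $Z_m\subset\cB^2$ be the set of tables having an orbit $x$ and a Jacobi field $\xi$ along it such that
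\[
|x_n-x_{n+1}|\ge1/m,\qquad |\xi_n|\le m\quad(n\in\Z),\qquad|\xi_0|+|\xi_1|=1,
\]
and such that one of the following holds:
\begin{itemize}
\item $x$ and $\xi$ have a common period $N\le m$;
\item there are periodic orbits $x^\pm$ of period at most $m$, whose multipliers $\mu$ all satisfy $|\log|\mu||\ge1/m$, with $|x_n-x_n^\pm|\le me^{-|n|/m}$ for $\pm n\ge0$.
\end{itemize}
The union of the sets $Z_m$ is the set of tables which are not Kupka--Smale. On compact subsets of $\A$, the map $f_\gamma$ depends continuously on $\gamma\in\cB^2$ in the $\cC^1$ topology. A diagonal extraction therefore shows that $Z_m$ is closed in $\cB^2$. It misses the smooth Kupka--Smale tables, which are dense in $\cB^j$. Hence $Z_m\cap\cB^j$ is nowhere dense in $\cB^j$. \qed

\section{Concentrated changes of curvature. Proof of Proposition~\ref{prop:good}}\label{sec:second}

All derivatives in this section are taken at $(0,\gamma_0)$. Constants depend only on $\gamma_0$ and on the orbit $x$.

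\subsection{The second derivative of $G$}
Formula \eqref{eq:E} involves only the values and the first derivatives of $\gamma$. Hence
\begin{equation}\label{eq:est}
\|\cE_\gamma w\|\le C\|w\|_1,\qquad
\|\cE_{\gamma\gamma}(w,w)\|\le C\|w\|_1^2,\qquad
\|\cE_{y\gamma}(\xi,w)\|\le C\|w\|_2\|\xi\| .
\end{equation}
In $\cE_{y\gamma}$, second derivatives of $w$ appear only when both differentiations fall on the first factor of \eqref{eq:E}. By \eqref{eq:reflection}, we obtain, uniformly in $n$,
\begin{equation}\label{eq:mixed}
\cE_{y\gamma}(\xi,w)_n=c_nB_n(w)\,\xi_n+O(\|w\|_1\|\xi\|),
\end{equation}
where $B_n(w)$ is the Hessian matrix at $0$ of the function $y\mapsto w(\psi_n(y))\cdot\nu(x_n)$.

Differentiating the equation that defines $z$ gives $z_v=0$ and
\begin{equation}\label{eq:zdot}
\dot z:=z_\gamma w=-(H|_{K^\perp})^{-1}(I-\Pi)\cE_\gamma w,\qquad\|\dot z\|\le C\|w\|_1 .
\end{equation}
Since $\Pi H=0$, the second derivatives of $z$ do not contribute to those of $G$ at $(0,0)$. For $\xi,\xi'\in K$ we get
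\begin{align*}
G_{vv}(\xi,\xi')&=\Pi\,\cE_{yy}(\xi,\xi'),\\
G_{vt}\,\xi&=\Pi\big[\cE_{y\gamma}(\xi,w)+\cE_{yy}(\xi,\dot z)\big],\\
G_{tt}&=\Pi\big[\cE_{\gamma\gamma}(w,w)+2\cE_{y\gamma}(\dot z,w)+\cE_{yy}(\dot z,\dot z)\big].
\end{align*}
The bilinear map $G_{vv}$ does not depend on $w$. By \eqref{eq:est}--\eqref{eq:zdot}, for $\xi,\eta\in K$,
\begin{equation}\label{eq:G2}
\begin{gathered}
\langle G_{vt}\xi,\eta\rangle=\sum_nc_n\,B_n(w)\xi_n\cdot\eta_n+O(\|w\|_1\|\xi\|\|\eta\|),\\
\|G_{tt}\|\le C\|w\|_1\|w\|_2 .
\end{gathered}
\end{equation}
For type $\infty$, we have used that $K$ is a finite-dimensional space of summable sequences.

\subsection{Choice of the deformation}
Let $\chi\colon\R\to\R$ be smooth, equal to $1$ near $0$, and supported in $[-1,1]$. For $\delta>0$ and $p'\in M$, set
\begin{equation}\label{eq:wdelta}
w_\delta(p')=\sum_{p\in\{x_0,x_1\}}\chi\Big(\frac{|p'-p|^2}{\delta^2}\Big)\,\frac{|p'-p|^2}{2}\,\nu(p).
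\end{equation}
As $\delta\to0$, we have $\|w_\delta\|_1=O(\delta)$ and $\|w_\delta\|_2=O(1)$. In particular, the matrices $B_n(w_\delta)$ are bounded uniformly in $n$ and $\delta$.

Fix $n$. For small $\delta$, the matrix $B_n(w_\delta)$ is the identity if $x_n\in\{x_0,x_1\}$, and is zero otherwise. Let $G^\delta$ be the map $G$ associated with $w_\delta$. By \eqref{eq:G2} and dominated convergence, $G^\delta_{tt}\to0$ and $G^\delta_{vt}\to J$, where $J\colon K\to K$ is given by
\[
\langle J\xi,\eta\rangle=\sum_{n:\ x_n\in\{x_0,x_1\}}c_n\,\xi_n\cdot\eta_n .
\]
All the $c_n$ are positive, so $\langle J\xi,\xi\rangle\ge c_0|\xi_0|^2+c_1|\xi_1|^2$. By \eqref{eq:jacobi}, $J$ is invertible.

The derivative of $dG^\delta$ at $(0,0)$ is the linear map
\[
(\xi,\sigma)\longmapsto\big(G_{vv}(\xi,\cdot)+\sigma G^\delta_{vt},\ \ G^\delta_{vt}\xi+\sigma G^\delta_{tt}\big),\qquad(\xi,\sigma)\in K\times\R .
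\]
As $\delta\to0$ it converges to
\[
(\xi,\sigma)\longmapsto\big(G_{vv}(\xi,\cdot)+\sigma J,\ J\xi\big).
\]
This limit is injective: the second component forces $\xi=0$, and the first then forces $\sigma=0$. The spaces are finite-dimensional, so $G^\delta$ is good at $(0,0)$ for small $\delta$. \qed

\begin{remark}
Theorem~\ref{thm:KS} also holds among tables with a prescribed finite symmetry group $\mathsf G\subset O(d)$. Replace each function space by its subspace of $\mathsf G$-equivariant maps, and in \eqref{eq:wdelta} sum over $p\in\mathsf G\cdot\{x_0,x_1\}$. Then $w_\delta$ is equivariant, and $J$ only gains nonnegative terms. The rest of the proof is unchanged.
\end{remark}

\section{Elliptic and maximizing orbits. Proof of Theorem~\ref{thm:planar}}\label{sec:planar}

We use the following observation twice. Let $\Lambda$ be a real $\cC^1$ function near $\gamma_0\in\cC^k$, with $d\Lambda(\gamma_0)\neq0$. Then the zeros of $\Lambda$ in a small closed ball around $\gamma_0$ form a thin set. Indeed, for an open set of directions, $\Lambda$ is strictly monotone on each segment of the ball with that direction.

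\begin{lemma}\label{lem:length}
Let $d\ge2$. Consider the tables in $\cB^k$ having two periodic orbits of nullity zero and of equal length, such that some reflection point of the first is not a reflection point of the second. These tables form a negligible set.
\end{lemma}

\begin{proof}
Both orbits have unique local continuations, whose lengths $L$ and $L'$ are $\cC^1$ functions of $\gamma$. An orbit is a critical point of the length, so \eqref{eq:reflection} gives
\[
dL(\gamma)w=\sum_n c_n\,w(x_n)\cdot\nu(x_n),
\]
and likewise for $L'$. Take $w$ supported near a point $x_n$ not visited by the second orbit, with $w(x_n)=\nu(x_n)$. Then $d(L-L')w>0$, and the observation applies to $L-L'$. For fixed periods, the triples formed by the table and the two orbits lie in a separable metric space. So countably many thin sets suffice.
\end{proof}

For smooth tables, the next perturbation was studied in \cite{DOP03,BG}. Once again, the signs allow us to ignore repeated reflections.

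\begin{lemma}\label{lem:twist}
Let $d=2$. Consider the tables in $\cB^k$ having an elliptic periodic point whose multipliers are not roots of unity and whose first Birkhoff coefficient vanishes. These tables form a negligible set.
\end{lemma}

\begin{proof}
Use the symplectic coordinates $(s,p)$, where $s\in\T$ and $p=-\partial_1\tau(s,s')$. Let $z_n=(s_n,p_n)$ be the orbit and $N$ its least period. Choose a linear symplectic complex coordinate $\zeta$, centred at $z_0$, in which $Df^N$ is multiplication by $\mu$. The Birkhoff normal form is
\[
\zeta\mapsto\mu\zeta(1+i\beta|\zeta|^2)+O(|\zeta|^4).
\]
Here $i\mu\beta$ is the coefficient of $\zeta^2\bar\zeta$ in $f^N$, plus an expression involving only $\mu$ and the quadratic terms. As long as $\mu^j\ne1$ for $1\le j\le4$, the number $\beta$ is a smooth function of the $3$-jet of $f^N$ at the periodic point. Since $k=6$, it is a $\cC^1$ function of $\gamma\in\cC^k$.

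Choose a smooth $w$ equal to $(s-s_n)^4\nu(s_n)$ near each $s_n$. Near $(s_n,s_{n+1})$, replacing $\gamma$ by $\gamma+tw$ adds to $\tau(s,s')$ the quantity
\[
t\cos\varphi_n\,(s-s_n)^4+t\cos\varphi_{n+1}\,(s'-s_{n+1})^4,
\]
up to terms of order five. So the $3$-jet of $f_{\gamma+tw}$ at $z_n$ is that of $\Theta_{n+1}\circ f_\gamma\circ\Theta_n$, where
\[
\Theta_n(s,p)=\big(s,\ p+4t\cos\varphi_n\,(s-s_n)^3\big).
\]
Composing along the orbit, the $3$-jet of $f^N_{\gamma+tw}$ at $z_0$ is that of $f_\gamma^N\circ(\mathrm{id}+tX_Q)$. Here $X_Q$ is the Hamiltonian vector field of the quartic form
\[
Q=\sum_{n=0}^{N-1}\big(\cos\varphi_n\,\ell_n^4+\cos\varphi_{n+1}\,\ell_{n+1}^4\big),\qquad\ell_n=ds\circ Df^n(z_0).
\]
The linear and quadratic terms are unchanged. The coefficient of $\zeta^2\bar\zeta$ in $X_Q$ is a nonzero multiple of the coefficient of $\zeta^2\bar\zeta^2$ in $Q$. The latter is the mean of $Q$ on the circle $|\zeta|=1$, which is positive. Hence $d\beta(\gamma)w\ne0$. We conclude by the observation and separability, as before.
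\end{proof}

We will use the following result of Xia and Zhang. It involves no perturbation of the table.

\begin{theorem}[{\cite[Section~4]{XZ}}]\label{thm:XZ}
Let a $\cC^\infty$ strongly convex planar table satisfy the following conditions.
\begin{itemize}
\item There are finitely many periodic points of each period, and each is either hyperbolic, or elliptic and Moser stable.
\item Whenever a stable and an unstable branch of hyperbolic periodic points meet, they have a transverse intersection.
\end{itemize}
Then every branch of every hyperbolic periodic point contains a transverse homoclinic point.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Let $\gamma\in\cB^\infty$ lie outside the negligible sets of Theorem~\ref{thm:KS} and of Lemmas~\ref{lem:length} and~\ref{lem:twist}.

By \ref{KS1}, no multiplier is a root of unity. So a periodic point which is not hyperbolic is elliptic with irrational rotation angle. Its first Birkhoff coefficient is nonzero, and Moser's twist theorem~\cite{Mos} gives \ref{pb}.

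A closed polygon with $N$ vertices turns by at least $2\pi/N$ at one of them. Hence every $N$-periodic orbit meets a fixed compact subset of $\A$. By \ref{KS1}, there are finitely many such orbits. Together with \ref{pb} and \ref{KS2}, this verifies the hypotheses of Theorem~\ref{thm:XZ}, and \ref{pa} follows.

For $p/q$ in lowest terms, the maximizing periodic orbits are those of maximal perimeter among configurations of type $(p,q)$. They exist and are totally ordered, so two distinct ones have no common reflection point~\cite{Ban}. By Lemma~\ref{lem:length} there is only one. It is a nondegenerate maximum, hence hyperbolic~\cite{MM}. This proves \ref{pc}.
\end{proof}

\section{A homoclinic orbit to the diameter. Proof of Theorem~\ref{thm:horseshoe}}\label{sec:diam}

Let $d\ge2$ and $\Delta=\max\tau$. A diameter $\{a,b\}$ defines a $2$-periodic orbit $\cP=\{(a,b),(b,a)\}$. The two lemmas below are classical in spirit; see \cite{BDR} for variational methods applied to homoclinic orbits of multidimensional billiards.

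\begin{lemma}\label{lem:hyp}
If the Hessian of $\tau$ at $(a,b)$ is negative definite, then $\cP$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $h$ be the Hermitian quadratic form extending this Hessian. A multiplier $\mu$ with $|\mu|=1$ would give a nonzero complex Jacobi field with $\xi_{n+2}=\mu\xi_n$. Since $|\mu|=1$, we would have
\[
0=(H\xi)_0\cdot\bar\xi_0+(H\xi)_1\cdot\bar\xi_1=h(\xi_0,\xi_1)+h(\xi_2,\xi_1)<0,
\]
which is absurd.
\end{proof}

\begin{lemma}\label{lem:homoclinic}
If the diameter is unique, some orbit other than $\cP$ converges to $\cP$ both in the past and in the future.
\end{lemma}

\begin{proof}
The function $c=\Delta-\tau$ is continuous and nonnegative on $M\times M$, and vanishes only on $\cP$. Choose disjoint neighbourhoods $U_a$ of $a$ and $U_b$ of $b$. Choose $\eta>0$ such that $c\ge\eta$ outside $(U_a\times U_b)\cup(U_b\times U_a)$.

For odd $N\ge3$, let $x^N$ minimize $\sum_{n=0}^{N-1}c(x_n,x_{n+1})$ among all $N$-periodic sequences in $M$. Comparison with the periodic word $abab\cdots ba$ shows that the minimum is at most $\Delta$. Since $N$ is odd, $x^N$ cannot alternate between $U_a$ and $U_b$. After a shift of indices, we may assume that $c(x^N_0,x^N_1)\ge\eta$.

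Let $x$ be a pointwise limit of a subsequence as $N\to\infty$. Then
\begin{equation}\label{eq:cost}
c(x_0,x_1)\ge\eta,\qquad\sum_{n\in\Z}c(x_n,x_{n+1})\le\Delta,
\end{equation}
and each $x_n$ maximizes $\tau(x_{n-1},\cdot)+\tau(\cdot,x_{n+1})$ on $M$. By the triangle inequality, this nonconstant function takes its minimum at $x_{n-1}$ and at $x_{n+1}$. So $x_n\neq x_{n\pm1}$, and $x_n$ is a critical point. Thus $x$ is an orbit. By \eqref{eq:cost}, it differs from $\cP$ and converges to $\cP$ in both directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horseshoe}]
Let $\gamma\in\cB^k$ lie outside the negligible sets of Theorem~\ref{thm:KS} and Lemma~\ref{lem:length}. By \ref{KS1} for $N=2$, every diameter is a nondegenerate maximum of $\tau$. By Lemma~\ref{lem:length}, the diameter is unique. Lemmas~\ref{lem:hyp} and~\ref{lem:homoclinic} show that it is a hyperbolic orbit with a homoclinic point, and this point is transverse by \ref{KS2}. Hence $\gamma\in\mathcal H$.

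Transverse homoclinic points persist under $\cC^1$-small perturbations of $f_\gamma$, so $\mathcal H$ is $\cC^2$-open. They give a horseshoe by the Birkhoff--Smale theorem.
\end{proof}

\section{Linear images of a planar table. Proof of Theorem~\ref{thm:affine} and Corollary~\ref{cor:degree}}\label{sec:affine}

\subsection{Invariant curves of rotation number $1/2$}
Let $d=2$. We lift the billiard map to a map $\tilde f(s,s')=(s',s'')$ of the strip $\{s<s'<s+1\}$. On this strip $\partial_{12}\tau>0$. We use two classical theorems on area-preserving twist maps.
\begin{itemize}
\item (Birkhoff; see \cite[Theorem~15.1]{MF}.) An essential invariant curve in $\A$ is a Lipschitz graph. In our coordinates it is $\{(s,g(s))\}$, where $g$ is an increasing bi-Lipschitz homeomorphism of $\R$ with $g(s+1)=g(s)+1$. For curves in a given compact subset of $\A$, the Lipschitz constants are bounded, locally uniformly in the table.
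\item (Angenent~\cite{Ang}.) If an area-preserving twist homeomorphism of the closed annulus has zero topological entropy, then it has an essential invariant curve of every rotation number between those of the two boundary circles.
\end{itemize}
Let $\cZ\subset\cB^2$ be the set of tables with an essential invariant curve of rotation number $1/2$. By Angenent's theorem, \emph{every table outside $\cZ$ has positive topological entropy}. The next two lemmas are standard, and we include the short proofs.

\begin{lemma}\label{lem:closed}
The set $\cZ$ is closed in $\cB^2$.
\end{lemma}

\begin{proof}
If $g$ has rotation number $1/2$, then $g^2(s_0)=s_0+1$ for some $s_0$. The chord $(s_0,g(s_0))$ is normal to the boundary. Hence $g(s_0)-s_0\in[\delta,1-\delta]$, with $\delta>0$ locally uniform in the table. By monotonicity, $g^2(s)-s\in[\delta,2-\delta]$ for all $s$.

A nearly grazing chord is followed by a nearly grazing chord. So $g(s)-s$ stays away from $0$ and $1$, locally uniformly in the table. The lemma now follows from Birkhoff's bound, the Arzel\`a--Ascoli theorem, and the continuity of the rotation number.
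\end{proof}

\begin{lemma}\label{lem:calib}
Let $g$ define an invariant curve of rotation number $1/2$.
\begin{enumerate}[label=(\roman*)]
\item The solutions of $g^2(s)=s+1$ are exactly the endpoints of the diameters, and $g$ maps each of them to the other endpoint.
\item Let $s_0\in\R$ and $s_{\pm1}=g^{\pm1}(s_0)$. Then $s_0$ maximizes $t\mapsto\tau(s_{-1},t)+\tau(t,s_1)$ on $[s_{-1},s_{-1}+1]\cap[s_1-1,s_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a primitive of $s\mapsto-\partial_1\tau(s,g(s))=\partial_2\tau(g^{-1}(s),s)$. Put
\[
\Phi(s,s')=\tau(s,s')+U(s)-U(s'),\qquad s\le s'\le s+1 .
\]
Both partial derivatives of $\Phi$ vanish on the graph of $g$. As $g$ is Lipschitz, $\Phi$ equals a constant $\Phi_0$ on this graph. Since $\partial_{12}\tau>0$, the derivative $\partial_2\Phi(s,s')$ has the sign of $s-g^{-1}(s')$, that is, of $g(s)-s'$. Hence $\Phi\le\Phi_0$, with equality exactly on the graph. This gives (ii).

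For (i), write
\[
2\tau(s,s')=\Phi(s,s')+\Phi(s',s+1)+U(1)-U(0)\le2\Phi_0+U(1)-U(0).
\]
Equality holds exactly when $g(s)=s'$ and $g(s')=s+1$. It is attained, because the rotation number is $1/2$.
\end{proof}

\subsection{Flattening the table onto a diameter}
Let $\Omega$ be analytic and strongly convex. After a similarity, the chosen diameter joins $(1,0)$ to $(-1,0)$. Parametrize $\partial\Omega$ analytically and counterclockwise by $\gamma(s)=(X(s),Y(s))$, with $\gamma(0)=(1,0)$ and $\gamma(\frac12)=(-1,0)$. The tangents at these two points are vertical.

The chord length in $\Omega_\eps$ satisfies
\[
\tau_\eps(s,s')^2=\eps^2\tau_1(s,s')^2+(1-\eps^2)\big(X(s)-X(s')\big)^2 .
\]
Both terms are maximal at $(0,\frac12)$. For the second term this maximum is nondegenerate, and it is unique up to exchanging the endpoints. So for $0<\eps<1$ the table $\Omega_\eps$ has a unique diameter, which is a hyperbolic orbit by Lemma~\ref{lem:hyp}.

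Put
\[
I=\{\eps\in(0,1):\ \Omega_\eps\in\cZ\}.
\]
This set is closed in $(0,1)$. For $\eps\in I$, let $g_\eps$ define a corresponding invariant curve. By Lemma~\ref{lem:calib}, we have $g_\eps(0)=\frac12$ and $g_\eps(\frac12)=1$, and $g_\eps^2(s)\ne s+1$ for $0<s<\frac12$. Time reversal replaces $g_\eps$ by $g_\eps^{-1}+1$. We may therefore assume that
\begin{equation}\label{eq:direction}
g_\eps^2(s)-1>s\qquad\text{for }0<s<\tfrac12 .
\end{equation}

\begin{proposition}\label{prop:flat}
If $I$ accumulates at $0$, then $\Omega$ is an ellipse.
\end{proposition}

\begin{proof}
Let $\eps_j\to0$ in $I$. Fix $s_0\in(0,\frac12)$, and put $X_0=X(s_0)\in(-1,1)$ and $s^j_\pm=g_{\eps_j}^{\pm1}(s_0)$. Then $s^j_-\in(-\frac12,0)$ and $s^j_+\in(\frac12,1)$. By Lemma~\ref{lem:calib}(ii), the point $s_0$ maximizes
\[
t\mapsto\tau_{\eps_j}(s_-^j,t)+\tau_{\eps_j}(t,s_+^j)\qquad\text{on }[0,\tfrac12].
\]
Pass to a subsequence such that $X(s^j_\pm)\to X_\pm$. In the limit, the interior point $X_0$ maximizes the convex function $X\mapsto|X-X_-|+|X-X_+|$ on $[-1,1]$. This function is therefore constant, which forces $\{X_-,X_+\}=\{-1,1\}$. Thus the points $\gamma(s^j_\pm)$ converge to the two ends of the diameter.

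Write the upper arc of $\partial\Omega$ as a graph $Y=h(X)$, with $h>0$ on $(-1,1)$. Let $m^j_\pm$ be the slope of the chord of $\Omega$ from $\gamma(s_0)$ to $\gamma(s^j_\pm)$. These two slopes converge, in some order, to $h(X_0)/(1+X_0)$ and $-h(X_0)/(1-X_0)$. For large $j$, the reflection law in $\Omega_{\eps_j}$ reads
\[
\arctan(\eps_jm^j_-)+\arctan(\eps_jm^j_+)=2\arctan\big(\eps_jh'(X_0)\big).
\]
Dividing by $\eps_j$ and letting $j\to\infty$, we get
\[
\frac{2h'(X_0)}{h(X_0)}=\frac1{1+X_0}-\frac1{1-X_0}.
\]
Since $X_0\in(-1,1)$ is arbitrary, $h^2=\lambda(1-X^2)$ for some $\lambda>0$. By analyticity, $Y^2=\lambda(1-X^2)$ on all of $\partial\Omega$.
\end{proof}

\begin{proposition}\label{prop:continuation}
If $\eps_*\in(0,1)$ is an accumulation point of $I$, then $I$ contains a neighbourhood of $\eps_*$.
\end{proposition}

\begin{proof}
The map $T_\eps=\tilde f_\eps^2-(1,1)$ is analytic in $(s,s',\eps)$. It has the hyperbolic fixed points $P=(0,\frac12)$ and $P'=(\frac12,1)$.

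Let $\eps\in I$. By \eqref{eq:direction}, every point of the graph of $g_\eps$ over $(0,\frac12)$ converges monotonically to $P$ under $T_\eps^{-1}$, and to $P'$ under $T_\eps$. Near its endpoints, this graph therefore lies in the local invariant manifolds. By invariance, it is the whole branch of $\Wu(P)$ leaving $P$ to the right. It is also the whole branch of $\Ws(P')$ reaching $P'$ from the left. Invariant manifolds are regular analytic curves, and $g_\eps$ is bi-Lipschitz. Hence $g_\eps$ is analytic on $[0,\frac12]$, with positive derivative.

This applies to $\eps_*$, because $I$ is closed. Fix $\sigma,\sigma'\in(0,\frac12)$ with $\sigma'>g_{\eps_*}^2(\sigma)-1$. Compact pieces of invariant manifolds depend analytically on parameters; see \cite{CFL}. So there is an open interval $I_*\ni\eps_*$ on which the initial arcs of the two branches are graphs of jointly analytic functions
\[
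g^{\mathrm u}\colon[0,\sigma']\times I_*\to\R,\qquad g^{\mathrm s}\colon[\sigma,\tfrac12]\times I_*\to\R,
\]
both strictly increasing in $s$. Shrinking $I_*$, we may assume that $T_\eps$ maps the graph of $g^{\mathrm u}(\cdot,\eps)$ over $[0,\sigma]$ into its graph over $[0,\sigma']$. It also maps the graph of $g^{\mathrm s}(\cdot,\eps)$ into itself.

For $\eps\in I\cap I_*$, both functions are restrictions of $g_\eps$, so they agree on $[\sigma,\sigma']$. These parameters accumulate at $\eps_*$. By the identity theorem, the two functions agree on $[\sigma,\sigma']$ for every $\eps\in I_*$.

For such $\eps$, they define an increasing homeomorphism $[0,\frac12]\to[\frac12,1]$. Its graph $\Gamma$ satisfies $T_\eps(\Gamma)\subset\Gamma$. Equality holds, because the endpoints of $\Gamma$ are fixed. The image $\tilde f_\eps(\Gamma)$ is a graph over $[\frac12,1]$ joining $P'$ to $P+(1,1)$. Thus $\Gamma\cup\tilde f_\eps(\Gamma)$ projects to an essential invariant curve of rotation number $1/2$, and $\eps\in I$.
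\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:affine}}
Assume that $\Omega$ is not an ellipse. By Proposition~\ref{prop:continuation}, the set of accumulation points of $I$ in $(0,1)$ is open and closed, and it is contained in $I$. By Proposition~\ref{prop:flat}, it is not the whole interval, so it is empty. By the same proposition, $I$ does not accumulate at $0$. Hence $I\cap(0,\eps_0]$ is finite for every $\eps_0<1$. This proves (i).

For (ii), we show that the closed set $\{A:A\Omega\in\cZ\}$ has measure zero. The table $A\Omega$ is isometric to $\Omega$ equipped with the quadratic form $Q=A^\top A$. Call $Q$ \emph{exceptional} if this table lies in $\cZ$. Since $A\mapsto A^\top A$ is a submersion, it is enough to prove that the exceptional forms have measure zero.

For $\theta\in\R$, let $\ell_\theta(q)=q\cdot(\cos\theta,\sin\theta)$. Let $a_\theta,b_\theta\in\partial\Omega$ be the points where $\ell_\theta$ is minimal and maximal, and let $m_\theta(q)=\det(b_\theta-a_\theta,q)$. The linear forms $\ell_\theta$ and $m_\theta$ are independent, and they are smooth in $\theta$. Set
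\[
Q(\theta,\alpha,\beta)=\alpha\,\ell_\theta^2+\beta\,m_\theta^2,\qquad\alpha,\beta>0 .
\]
Let $\Sigma$ be the relatively closed set of triples for which $Q(\theta,\alpha,\beta)$ is exceptional and has $[a_\theta,b_\theta]$ as a diameter.

Every exceptional form $Q$ comes from a point of $\Sigma$. Indeed, the tangents at the ends of a diameter for $Q$ are parallel, and they are $Q$-orthogonal to it. So this diameter is some $[a_\theta,b_\theta]$, and $Q$ is diagonal in the coordinates $(\ell_\theta,m_\theta)$.

Fix $\theta$ and $\alpha$. If $(\theta,\alpha,\beta_0)\in\Sigma$, then decreasing $\beta$ flattens the corresponding table onto a diameter. That table is not an ellipse. By the first paragraph, only countably many $\beta<\beta_0$ are exceptional. So the slices of $\Sigma$ in the variable $\beta$ are countable, and $\Sigma$ has measure zero by Fubini's theorem. A smooth map between three-dimensional manifolds sends null sets to null sets. This proves (ii). \qed

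\subsection{Proof of Corollary~\ref{cor:degree}}
If $\gamma=(X,Y)$ parametrizes an ellipse, then the functions $1,X,Y,X^2,XY,Y^2$ are linearly dependent. This is an algebraic condition on the coefficients of $\gamma$. It fails for $(\cos2\pi s+\cos4\pi s,\ \sin2\pi s)$. So for $n\ge2$ the ellipses have measure zero in $\mathcal T_n$.

The set $\mathcal T_n$ is invariant under $GL_2(\R)$. By the proof of Theorem~\ref{thm:affine}(ii) and Fubini's theorem, the set $\{(\gamma,A):A\gamma\in\cZ\}$ has measure zero in $\mathcal T_n\times GL_2(\R)$. Hence $A^{-1}(\cZ\cap\mathcal T_n)$ has measure zero for some $A$, and so does $\cZ\cap\mathcal T_n$. By Lemma~\ref{lem:closed}, the complement of $\cZ$ in $\mathcal T_n$ is open. On this complement the entropy is positive. \qed

\end{document}
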